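\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\def\q{{\bf q}}
\def\fa{\mathfrak a}
\def\fb{\mathfrak b}

\title{Pseudocollisions in the 3-body problem on the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the gravitational 3-body problem in spaces of constant positive curvature has pseudocollisions: solutions that are free of collisions, become singular in finite time, and have no limiting configuration. They exist for all masses outside a proper analytic subset and for every value of the energy. Their initial conditions have full Hausdorff dimension among those with the given energy and zero angular momentum. Two bodies cannot behave in this way, so the number three is optimal. This answers, for positive curvature, a question of Diacu, P\'erez-Chavela, and Santoprete, and shows that the theorems of Painlev\'e and von Zeipel both fail on the sphere.
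\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Our aim is to prove that three bodies moving on a sphere under their mutual attraction can reach a singularity in finite time without colliding and without tending to any position. In Euclidean space such behavior requires at least four bodies.

\subsection{History of the problem}

In his Stockholm lectures, Paul Painlev\'e proved that all singularities of the Newtonian 3-body problem are collisions, and conjectured that more bodies allow other singularities, called pseudocollisions, \cite{Pai}. In 1908, Hugo von Zeipel showed that the motion must then become unbounded in finite time, \cite{Zei}. John Mather and Richard McGehee found unbounded motions of this kind for four bodies on a line, at the price of infinitely many regularized binary collisions, \cite{MM}. Examples without collisions were given by Zhihong Xia for five bodies in space, \cite{Xia}, by Joseph Gerver for many bodies in the plane, \cite{Ger}, and by Jinxin Xue for four bodies in the plane, \cite{Xue}; see also \cite{GHX}.

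\subsection{Singularities in curved space}

Florin Diacu, Ernesto P\'erez-Chavela, and Manuele Santoprete formulated the $n$-body problem in spaces of constant curvature $\kappa$, \cite{DPS}. Their Theorem 1 shows that, for $\kappa>0$, three bodies already have singular solutions with no Euclidean counterpart. For suitable masses, two of them equal, there are isosceles solutions in which two bodies collide while the third lies at the antipodal point. These solutions still have a limiting configuration, and this configuration contains a collision. The existence of pseudocollisions was left open in \cite[Sections 2.2 and 4.2]{DPS}.

Diacu returned to the subject in \cite{Dia}, where he proved that every singular solution approaches the set of collisions and antipodal configurations. He raised the question of pseudocollisions again, and remarked that the compactness of the sphere appears to rule them out for $\kappa>0$. Collisions of two bodies on the sphere were later studied in \cite{AB}. We know of no earlier example of a pseudocollision for $\kappa\ne0$, for any number of bodies.

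\subsection{Our approach}

Compactness turns out to help. If the angular momentum is zero, a tight binary and a third body that leave the vicinity of a triple collision move in opposite directions along almost the same great circle. They soon become almost antipodal, rebound, and return. So the sphere does the work of the fourth body in \cite{MM}. If the binary shrinks geometrically, infinitely many such trips fit into a finite time.

The main difficulty is to achieve this without binary collisions. The bodies must leave the great circle, but conservation of area then makes their deviation from it grow in comparison with the shrinking binary. We overcome this by steering. The deviation is multiplied at each encounter by a $2\times2$ matrix, which we select through the phase of the binary. These matrices generate a semigroup large enough to contract any given deviation while the binary shrinks.

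We borrow several ideas. The description of triple collision is McGehee's, \cite{McG}, and the construction of a Cantor set of orbits that repeatedly draw energy from a binary goes back to \cite{MM}. The spiraling near Euler's configuration is central to Richard Moeckel's work on chaotic motions, \cite{Moe}. The shear of Keplerian motion serves as a source of expansion in \cite{Xue}.

\section{Summary of results}

\subsection{Singularities}

Our main result is Theorem \ref{main}, proved in Section 6. It states that the 3-body problem in ${\bf S}^2$ has pseudocollisions for every energy and for all masses outside a proper real-analytic subset of $(0,\infty)^3$. The admissible masses thus form an open and dense set of full measure, and need no symmetry or smallness. The initial conditions of these solutions have Hausdorff dimension 8 in the 8-dimensional set of given energy and zero angular momentum. Proposition \ref{two} shows that two bodies have no pseudocollisions.

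A change of units extends these results to every $\kappa>0$. Since ${\bf S}^2$ is invariant in the spheres of higher dimension, three bodies have pseudocollisions there too.

\subsection{Flights and encounters}

In Section 3 we reduce and regularize the equations, and identify two Euclidean problems that govern the encounters near triple collision and near collision-antipodal configurations. Section 4 estimates the flight between encounters. In Section 5 we study the matrices attached to the encounters. One computation needed there is given in the Appendix.

\subsection{Some remarks on what remains open}

We do not prove that the exceptional set of masses is empty. Since we control it by analytic continuation, our argument does not decide any individual triple, such as that of equal masses. We also leave open the cases $n\ge4$ and $\kappa<0$.

\section{Equations of motion}

\subsection{The problem}

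Bodies of masses $m_i>0$ have positions $\q_i$ on the unit sphere ${\bf S}^2$ and geodesic distances $d_{ij}\in(0,\pi)$. Their motion is given by the Hamiltonian
$$H=\frac12\sum_i m_i|\dot\q_i|^2-U,\qquad U=\sum_{i<j}m_im_j\cot d_{ij},$$
and preserves the energy $H=h$ and the angular momentum ${\bf c}=\sum m_i\q_i\times\dot\q_i$, \cite{DPS}.

\begin{definition}
A solution with maximal forward interval of existence $[0,t^*)$ ends in a pseudocollision if $t^*<\infty$ and its configuration has no limit as $t\to t^*$.
\end{definition}

No regularization is allowed in this definition: there are no collisions or antipodal pairs before $t^*$.

\subsection{Reduction and regularization}

Take three bodies, fix $h$, and let ${\bf c}={\bf 0}$. Put
$$M=m_1+m_2,\qquad \mu=\frac{m_1m_2}{M},\qquad \nu=\frac{Mm_3}{M+m_3}.$$
Define the point $Q$ and the tangent vector $x$ at $Q$, of length $r=d_{12}$, by
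$$\q_1=\exp_Q(-m_2x/M),\qquad \q_2=\exp_Q(m_1x/M).$$
Let $R\in(0,\pi)$ be the distance from $Q$ to $\q_3$. We identify the tangent plane at $Q$ with ${\bf C}$ so that $1$ points towards $\q_3$, and write $x=x_1+ix_2=re^{i\psi}$. Then $(x,R)$ are coordinates modulo rotations. The condition ${\bf c}={\bf 0}$ means that the momentum has the form $p\cdot dx+P\,dR$. We put $\ell=x_1p_2-x_2p_1$.

Let $v_\parallel,v_\perp$ be the components of $\dot Q$ along and across $x$, and let $\Omega$ be the angular velocity of $x$ relative to parallel transport. With $s_1=-m_2r/M$ and $s_2=m_1r/M$, twice the kinetic energy of the first two bodies is
$$Mv_\parallel^2+\mu\dot r^2+\sum_{i=1}^2m_i(v_\perp\cos s_i+\Omega\sin s_i)^2.$$
Since $m_1s_1+m_2s_2=0$, the inverse of the matrix of the last sum is
$$\begin{pmatrix}1/M+r^2f_1&rf_2\\ rf_2&1/(\mu r^2)+f_3\end{pmatrix},$$
with $f_1,f_2,f_3$ analytic in $r^2$. If $(v_1,v_2)$ and $(v_3,v_4)$ are the velocities of $Q$ and $\q_3$ along and across the arc from $Q$ to $\q_3$, then
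$$\dot R=v_3-v_1,\qquad \dot\psi=\Omega-\frac{v_4-v_2\cos R}{\sin R}.$$
So the momenta dual to $\Omega$, $\dot Q$, $\dot\q_3$ are $\ell$, $(-P,\ell\cot R)$, $(P,-\ell/\sin R)$, and
\begin{equation}\label{H}
H=\frac{|p|^2}{2\mu}+\frac{P^2}{2\nu}+\frac{\ell^2}{2\sin^2R}\Big(\frac{\cos^2R}{M}+\frac1{m_3}\Big)+F-U.
\end{equation}
Here $F$ is a quadratic form in $\ell$ and $x_1\ell\cot R+x_2P$ whose coefficients are analytic in $r^2$.

We now use Levi-Civita's transformation $x=z^2$, $p=\zeta/(2\bar z)$, where $z=z_1+iz_2$ and $\zeta=\zeta_1+i\zeta_2$, and we identify $(z,\zeta)$ with $(-z,-\zeta)$. Then $r=|z|^2$ and $2\ell=z_1\zeta_2-z_2\zeta_1$. After the change of time ${}'=r\,d/dt$, the motion takes place on the zero level of the Hamiltonian
\begin{equation}\label{Gamma}
\Gamma=r(H-h)=\frac{|\zeta|^2}{8\mu}+\frac{|z|^2}{a}-m_1m_2+\Gamma_1,
\end{equation}
where $1/a$ stands for the function
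$$\frac1a=\frac{P^2}{2\nu}-Mm_3\cot R-h,$$
and
\begin{multline}\label{Gamma1}
\Gamma_1=\frac{r\ell^2}{2\sin^2R}\Big(\frac{\cos^2R}{M}+\frac1{m_3}\Big)+rF+m_1m_2(1-r\cot r)\\
-rm_3(m_1\cot d_{13}+m_2\cot d_{23}-M\cot R).
\end{multline}
The function $\Gamma$ is analytic at the binary collisions $z=0$, and $z'\ne0$ there.

Exchanging the indices 1 and 3 gives a second chart, which regularizes the collisions of the pair $\{2,3\}$. Until the last step of the proof we work with the regularized flow in these two charts. The reflection $(z,\zeta)\mapsto(\bar z,\bar\zeta)$ is a symmetry, so the set $z_2=\zeta_2=0$ is invariant. By a \emph{collinear} orbit we mean an orbit in this set with $m_2$ between $m_1$ and $m_3$. Along such an orbit, the variations of $(z_2,\zeta_2)$ satisfy a linear Hamiltonian system, the \emph{normal equation}. This system and the change of chart preserve $dz_2\wedge d\zeta_2$.

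\subsection{Two limit problems}

Replace $(z,\zeta,R,P)$ by
$$(\lambda^{1/2}z,\ \zeta,\ \lambda R,\ \lambda^{-1/2}P)\quad\text{or}\quad(\lambda^{1/2}z,\ \zeta,\ \pi-\lambda R,\ -\lambda^{-1/2}P).$$
Both substitutions multiply the symplectic form by a constant, and in both cases $\Gamma$ extends analytically to $\lambda=0$. The limit is the regularization of the Euclidean problem
\begin{multline}\label{limit}
\frac{|p|^2}{2\mu}+\frac{P^2+\ell^2/R^2}{2\nu}-\frac{m_1m_2}{r}\\
-\sigma m_3\Big(\frac{m_1}{|R+\sigma m_2x/M|}+\frac{m_2}{|R-\sigma m_1x/M|}\Big)=0,
\end{multline}
with $\sigma=1$ in the first case and $\sigma=-1$ in the second. In the limit, $1/a=P^2/(2\nu)-\sigma Mm_3/R$.

The \emph{attractive problem}, $\sigma=1$, is the planar Newtonian problem with zero energy and zero angular momentum. In the \emph{repulsive problem}, $\sigma=-1$, the third body is represented by its antipode, which repels the other two. Both problems are invariant under scaling, and we identify orbits that differ by a scaling.

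\section{Motion of a tight binary}

\subsection{Channels}

Where $a>0$, define
$$w_k=\frac{z_k}{\sqrt a}+\frac{i\zeta_k}{\sqrt{8\mu}},\qquad \theta=-\arg w_1,\qquad \xi=\frac{w_2}{w_1},\qquad Y=R+\frac{aP\,z\cdot\zeta}{4\nu}.$$
The number $a$ measures the size of the binary, $\theta\in{\bf R}/\pi{\bf Z}$ is its phase, and $\xi\in{\bf C}={\bf R}^2$ is its deviation from collinear motion. The reflection acts by $\xi\mapsto-\xi$.

Let $\rho$ be large. In this section, the implied constants depend only on the masses and on $h$. Consider the points of $\Gamma=0$ at which
$$0<a\le2\rho^{-1}\sin R,\qquad |w_1|^2+|w_2|^2\le2m_1m_2,\qquad|\xi|\le1.$$
At these points $Y=R+O(a)$, and with $\varepsilon=a/\sin Y=O(1/\rho)$ we have
$$P=\pm\sqrt{2\nu/a}\,(1+O(\varepsilon)).$$
Those that also satisfy $\rho a\le Y\le\pi-\rho a$ form the \emph{channel} of the pair $\{1,2\}$. Its ends, $Y=\rho a$ and $Y=\pi-\rho a$, each taken with a sign of $P$, are called \emph{gates}. The pair $\{2,3\}$ has its own channel. For the limit problems we use the same definitions, replacing $\sin R,\sin Y$ by $R,Y$ and omitting the upper bound on $Y$.

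\begin{lemma}\label{channel}
For large $\rho$ and each sign of $P$, the variables $(Y,a,\theta,\xi)$ are coordinates in the channel, $\theta$ increases along orbits, and
\begin{equation}\label{slow}
\frac{dY}{d\theta}=\pm ba(1+O(\varepsilon)),\qquad\frac{d\log a}{d\theta}=O(\varepsilon^2),\qquad\frac{d\xi}{d\theta}=O(\varepsilon^2),
\end{equation}
where $b=m_1m_2\sqrt{\mu/\nu}$. The error terms keep their orders under $\partial_\theta$, $\partial_\xi$, $a\partial_a$, and $\sin Y\,\partial_Y$, and the last one is $O(\varepsilon^2|\xi|)$. The same holds in the limit problems, where the error terms are analytic functions of $\varepsilon,\theta,\xi$ and the masses, also at $\varepsilon=0$.
\end{lemma}

\begin{proof}
We have $z,\ell=O(\sqrt a)$, $\zeta=O(1)$, and $P=O(1/\sqrt a)$. The last bracket of \eqref{Gamma1} has no term linear in $x$, by the choice of $Q$, so it is $O(r^2/\sin^3R)$. Hence every term of $\Gamma_1$ is $O(\varepsilon^2)$. This bound persists under repeated application of $\sqrt a\,\partial_z$, $\partial_\zeta$, $a^{-1/2}\partial_P$, and $\sin R\,\partial_R$. The equations
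$$|w_1|^2(1+|\xi|^2)=m_1m_2-\Gamma_1,\qquad R=Y-aP\,z\cdot\zeta/(4\nu)$$
therefore determine $|w_1|$ and $R$ by the contraction principle. This gives the coordinates.

The function $a$ Poisson commutes with $\Gamma-\Gamma_1$, so $(\log a)'=O(\varepsilon^2/\sqrt a)$. Hamilton's equations also give
\begin{align*}
w_k'&=-i(2\mu a)^{-1/2}w_k+O(\varepsilon^2/\sqrt a),& R'&=rP/\nu+O(\varepsilon^2\sqrt a),\\
(z\cdot\zeta)'&=2m_1m_2-4r/a+O(\varepsilon^2),& (aP)'&=O(\varepsilon^2).
\end{align*}
Thus $\theta'=(2\mu a)^{-1/2}(1+O(\varepsilon^2))$ and $Y'=m_1m_2aP/(2\nu)+O(\varepsilon^2\sqrt a)$. Equations \eqref{slow} and the bounds on the derivatives follow. The right hand side of the equation for $\xi$ vanishes at $\xi=0$ by symmetry, which yields the factor $|\xi|$.

In the limit problems all these expressions, once scaled, are analytic in $z/\sqrt a$, $\zeta$, $a/R$, and the masses, because $P\sqrt a=\pm\sqrt{2\nu(1+\sigma Mm_3a/R)}$.
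\end{proof}

\subsection{Flights}

We next follow an orbit on the sphere from one end of a channel to the other. The size and the deviation hardly change, while the final phase is very sensitive to the initial size.

\begin{lemma}\label{flight}
Let $\rho$ be large. An orbit that enters a channel through a gate at $(a,\theta,\xi)$, with $a\le\rho^{-2}$ and $|\xi|\le1/2$, reaches the opposite gate after a physical time $O(\sqrt a)$. Its coordinates $(a_1,\theta_1,\xi_1)$ there satisfy
\begin{equation}\label{C0}
\log(a_1/a)=O(1/\rho),\qquad\xi_1-\xi=O(|\xi|/\rho).
\end{equation}
For a tangent vector to the first gate, put $S=|d\log a|+|d\theta|+|d\xi|$. Then
\begin{equation}\label{C1}
d\theta_1=-\frac{\pi}{ba}\big(d\log a+O(S/\rho)\big),\qquad|d\log a_1|+|d\xi_1|=O\Big(\frac{S}{\rho^2a}\Big).
\end{equation}
\end{lemma}

\begin{proof}
Replacing $Y$ by $\pi-Y$ if necessary, assume that $Y$ increases. As long as the size stays within a factor 2 of its initial value $a$, we have
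$$\int\varepsilon^2d\theta=O\Big(\int\frac{a\,dY}{\sin^2Y}\Big)=O(1/\rho).$$
By \eqref{slow}, the orbit then stays in the channel until it reaches the other gate, and \eqref{C0} holds. The phase increases by $O(1/a)$ and $dt/d\theta=O(a^{3/2})$, which gives the time.

Let $y,u,\chi$ be the variations of $Y,\log a,\xi$ at fixed $\theta$. Their initial values are
$$y_0=O(\rho aS),\qquad u_0=d\log a+O(S/\rho^2),\qquad\chi_0=O(S).$$
With $Z=|u|+|\chi|+|y|/\sin Y$, Lemma \ref{channel} gives
$$\frac{dy}{dY}=u+O(\varepsilon Z),\qquad\frac{d(u,\chi)}{dY}=O\Big(\frac{aZ}{\sin^2Y}\Big).$$
Put $g(Y)=1/\rho+a/(\pi-Y)^2$. Along the flight,
$$\frac{aY}{\sin^2Y}=O(g),\qquad\int_{\rho a}^Y\frac{as\,ds}{\sin^3s}=O(g),\qquad\int_{\rho a}^Yg(s)\,ds=O(Y/\rho).$$
Suppose that $|y|\le KSY$ up to some point, for a constant $K\ge1$. Gronwall's inequality gives $|u-u_0|+|\chi-\chi_0|=O(KSg)$ up to that point. Hence $dy/dY=u_0+O(KSg)$, and
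$$y=y_0+(Y-\rho a)u_0+O(KSY/\rho).$$
If we fix $K$ large and then take $\rho$ large, this improves the assumed bound, which consequently holds throughout the flight. At its end,
$$y=\pi\,d\log a+O(S/\rho),\qquad|u|+|\chi|=O\big(S/(\rho^2a)\big).$$
Differentiating the equation of the second gate, we obtain
$$y+\rho a_1u+ba(1+O(1/\rho))\,d\theta_1=0.$$
This proves the first relation in \eqref{C1}. The second follows because $d\log a_1$ and $d\xi_1$ differ from $u$ and $\chi$ by $O(\rho^{-2})\,d\theta_1$.
\end{proof}

\section{Scattering orbits}

In this section we deal only with the limit problems.

\begin{definition}
A scattering orbit is a collinear orbit of a limit problem that lies in a channel for all large negative times, and in a channel for all large positive times.
\end{definition}

\subsection{The matrix and the gain}

By Lemma \ref{channel}, the quantity $X=Y/a$ satisfies $dX/d\theta=\pm b+O(1/X)$ in a channel. So for every large $\rho$, a scattering orbit $\gamma$ crosses one gate on its way in and one on its way out, both transversally. We call them its entrance and exit gates. Let $N_\rho(\gamma)$ be the real $2\times2$ matrix by which the normal equation carries the variation of $\xi$ from the first to the second. In each channel put
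$$\Lambda=m_1m_2\sqrt{\mu a},$$
using the masses of the corresponding pair. Let $G_\rho(\gamma)$ be the value of $\Lambda$ at the entrance divided by its value at the exit.

By a \emph{family} we mean the scattering orbits through an analytic curve transverse to the collinear flow, taken modulo scaling.

\begin{lemma}\label{asym}
As $\rho\to\infty$, $N_\rho$ and $G_\rho$ converge to limits $N$ and $G>0$, which depend analytically on the orbit and the masses, and $\det N=G$. On a compact parameter interval of a family, $N_\rho\to N$ uniformly and $G_\rho\to G$ in $C^1$. Moreover, the derivatives of the entrance and exit phases with respect to the parameter are nonzero and $O(\log\rho)$.
\end{lemma}

\begin{proof}
It suffices to treat the outgoing end. Start at a fixed value of $\theta$ at which $X$ is large, and let the initial data and the masses vary in a small complex neighborhood, keeping $\theta$ real. By Lemma \ref{channel}, ${\rm Re}\,X$ grows linearly and $X=b\theta+O(\log\theta)$ uniformly. The derivative of $\log a$ and the coefficients of the linearized equation for $\xi$ are $O(\theta^{-2})$. So $\log a$ and the fundamental matrix converge uniformly, with error $O(1/\theta)$, and their limits are holomorphic.

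For fixed masses, Cauchy's estimates show that the derivatives of $X$ and of $\log a-\log a(\infty)$ with respect to the parameter, at fixed $\theta$, are $O(\log\theta)$ and $O(1/\theta)$. The gate $X=\rho$ is reached when $\theta$ is comparable to $\rho$. Thus the exit phase has derivative $O(\log\rho)$, and the derivative of $\log a$ at the gate differs from that of $\log a(\infty)$ by $O(\rho^{-1}\log\rho)$. The derivative of the phase is nonzero because both the family and the gate are transverse to the flow.

Finally, the invariant form $dz_2\wedge d\zeta_2$ is $\sqrt{8\mu a}\,|w_1|^2$ times the area form of the $\xi$-plane, and $|w_1|^2\to m_1m_2$. Therefore $\det N=G$.
\end{proof}

We call $G(\gamma)$ the \emph{gain} of $\gamma$. The time-reversed orbit $\bar\gamma$ has gain $1/G(\gamma)$.

\subsection{The repulsive problem}

For collinear motion with $\sigma=-1$, the variables $z,\zeta$ are real. Put $y=R-m_2r/M>0$. Then
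\begin{equation}\label{rep}
\frac{\zeta^2}{8\mu}+rB=m_1m_2,\quad\text{where}\quad B=\frac{P^2}{2\nu}+\frac{m_1m_3}{y}+\frac{m_2m_3}{y+r},
\end{equation}
and $\dot P=m_1m_3y^{-2}+m_2m_3(y+r)^{-2}$. For $\varphi\in{\bf R}/\pi{\bf Z}$, let $A_\varphi$ be the orbit with initial conditions
$$P=0,\qquad B=1,\qquad z=\sqrt{m_1m_2}\cos\varphi,\qquad\zeta=-\sqrt{8\mu m_1m_2}\sin\varphi.$$
They determine $y$ uniquely, as an analytic function of $\varphi$ and the masses.

\begin{lemma}\label{repulsive}
For all masses, the $A_\varphi$ form a family of scattering orbits, and $G(A_{-\varphi})=1/G(A_\varphi)$. For masses outside a proper analytic subset of $(0,\infty)^3$, the function $G(A_\varphi)$ is not constant, and the matrices $N(A_\varphi)$ span a space of dimension at least three.
\end{lemma}

\begin{proof}
By \eqref{rep}, $r\le m_2y/m_3$. So $y$ is comparable to $R$, and $0<\dot P=O(R^{-2})$. Hence $R$ is strictly convex with a minimum at $t=0$, the regularized motion exists for all times, and $P$ has finite nonzero limits as $t\to\pm\infty$. Then $R\to\infty$ while $r$ and $a$ stay bounded, so both ends of the orbit lie in the channel. The curve of initial conditions is transverse to the flow because $\dot P>0$. Time reversal exchanges $\varphi$ and $-\varphi$.

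In the Appendix we find $\varphi_1,\varphi_2,\varphi_3$ and masses for which $G(A_{\varphi_1})\ne1=G(A_0)$ and the three matrices $N(A_{\varphi_j})$ are linearly independent. By Lemma \ref{asym}, the product of $G(A_{\varphi_1})-1$ and the Gram determinant of these matrices is analytic on $(0,\infty)^3$. It does not vanish identically, and we exclude its zeros.
\end{proof}

\subsection{The attractive problem}

For collinear motion with $\sigma=1$, let $U$ be the Newtonian force function, and put
$$I=\mu r^2+\nu R^2,\qquad V=\sqrt I\,U,\qquad v=\dot I/(2I^{1/4}).$$
The function $V$ depends only on the shape, which we measure by the arc length $\alpha$ on $I=1$ in the mass metric. The flow modulo scaling is the flow on McGehee's triple collision manifold. We use the following facts from \cite{McG}.

There are exactly two rest points, $E^-$ and $E^+$, which represent the homothetic collapse and expansion of Euler's configuration. They are hyperbolic saddles, with $v=-v_0$ and $v=v_0$, where $v_0^2=2\min V$. On all other orbits $v$ is strictly increasing, and each half-orbit either tends to a rest point or has $|v|\to\infty$. Also $v^2\le2V$, and between binary collisions
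\begin{equation}\label{dv}
|dv/d\alpha|=\tfrac12\sqrt{2V-v^2},
\end{equation}
with $\alpha$ monotone as long as $v^2<2V$.

A half-orbit with $|v|\to\infty$ ends in a channel. Indeed, $V\to\infty$, so $r/R\to0$ in one of the two charts. There $\zeta$ is bounded and $\dot I=z\zeta+2RP$. Hence $RP^2\to\infty$, so $a/R\to0^+$, and \eqref{Gamma} gives $|w_1|^2\to m_1m_2$.

The next lemma is of a kind known from \cite{McG} and \cite{Sim}. We include a proof.

\begin{lemma}\label{branch}
For masses outside a proper analytic subset of $(0,\infty)^3$, some unstable branch of $E^-$ ends in a channel.
\end{lemma}

\begin{proof}
Fix one unstable branch of $E^-$. This branch and the two stable branches of $E^+$ cross $v=0$ transversally, at points that depend analytically on the masses. So the masses for which the branch tends to $E^+$ form an analytic set. If this set were all of $(0,\infty)^3$, the connecting orbit would vary continuously with the masses. The number of its binary collisions, which are transverse crossings of $z=0$, would then be constant.

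Take the masses $(1,m,1)$ with $m$ small, and represent the shapes by the positions $(0,u,1)$, $0<u<1$. Then $|d\alpha/du|\le C\sqrt m$ and $C^{-1}\le V\le C/(u(1-u))$, with $C$ independent of $m$. By \eqref{dv}, $v$ increases by $O(\sqrt m)$ along each collision-free part of the connection. Its total increase, $2v_0$, is bounded below. So the number of collisions tends to infinity as $m\to0$, a contradiction.
\end{proof}

Let $\mathcal E$ be the union of the sets excluded in Lemmas \ref{repulsive} and \ref{branch} and of their images under permutations of the masses. It is a proper analytic subset. From now on \emph{the masses lie outside $\mathcal E$ and are labeled so that $m_2$ is the smallest}.

A stable branch of $E^-$ has $v<-v_0$, so it comes from the channel of some pair $\fa$. The unstable branch of Lemma \ref{branch} ends in the channel of some pair $\fb$, possibly equal to $\fa$. The orbits on one side of the stable branch form a family $T_s$, $0<s<s_0$, of scattering orbits from $\fa$ to $\fb$, which converges to the union of the two branches as $s\to0$.

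Measured by $dt/I^{3/4}$, the time that $T_s$ spends in a small box around $E^-$ tends to infinity. During this time $\log I$ decreases at a rate close to $2v_0$. The two parts of the orbit outside the box contribute to the gain factors that have positive limits. Hence $G(T_s)\to\infty$. In particular, the gain is not constant on the families $T_s$ and $\bar T_s$.

\subsection{Steering the deviation}

Write $A^{\fa}_\varphi$ and $A^{\fb}_\varphi$ for the orbits of Lemma \ref{repulsive} that belong to the two pairs. In the sequence
\begin{equation}\label{block}
T_s,\quad A^{\fb}_0,\quad\bar T_s,\quad A^{\fa}_\varphi,
\end{equation}
read cyclically, attractive and repulsive encounters alternate, and each orbit arrives through the channel by which the previous one leaves. Put
$$W_\varphi=N(A^{\fa}_\varphi)N(\bar T_s)N(A^{\fb}_0)N(T_s),\qquad\text{so that}\qquad\det W_\varphi=G(A^{\fa}_\varphi).$$

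\begin{lemma}\label{rotation}
There is an $s$ for which $W_0$ is conjugate to a rotation by an irrational multiple of $\pi$.
\end{lemma}

\begin{proof}
Normalize Euler's configuration by $d_{13}=1$, and write $u_1=d_{12}$ and $u_3=d_{23}=1-u_1$. Along the homothetic orbit of size $D(t)$, transverse displacements $\eta_i$ of the bodies satisfy $\ddot\eta=-D^{-3}\mathcal A\eta$, where
$$(\mathcal A\eta)_i=\sum_{j\ne i}m_j(\eta_i-\eta_j)/d_{ij}^3.$$
Translations give the eigenvalue $0$ of $\mathcal A$, and rotations give an eigenvalue $\lambda_1$. The equations of the central configuration read
\begin{gather*}
\lambda_1=m_1+m_3+m_2(u_1^{-2}+u_3^{-2}),\\
\frac{m_1+m_2}{u_1^3}=\lambda_1+m_3\frac{1+u_3}{u_3^2},\qquad\frac{m_2+m_3}{u_3^3}=\lambda_1+m_1\frac{1+u_1}{u_1^2}.
\end{gather*}
Since the trace of $\mathcal A$ is $\sum_{i<j}(m_i+m_j)/d_{ij}^3$, the remaining eigenvalue $\lambda_2$ satisfies
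$$\lambda_2-\lambda_1=m_1(1+u_1^{-1}+u_1^{-2})+m_3(1+u_3^{-1}+u_3^{-2})>\lambda_1,$$
where we used $m_2\le m_1,m_3$. As $D^3=9\lambda_1t^2/2$, the corresponding mode obeys $t^2\ddot\eta=-(2\lambda_2/9\lambda_1)\eta$. It oscillates, because $2\lambda_2/(9\lambda_1)>1/4$.

The angle $\psi$ is a nonzero multiple of this mode divided by $D$. So the normal equation, written in the variables $(\psi,\ell/I^{1/4})$ with time element $dt/I^{3/4}$, has nonreal eigenvalues at $E^-$ and $E^+$. Its solutions turn clockwise at both points, since $\dot\psi$ is a positive multiple of $\ell$. In small boxes around these points, they turn clockwise at a rate bounded away from zero.

We can now factor $W_0=C_3\Phi_+C_2\Phi_-C_1$, where $\Phi_-$ and $\Phi_+$ describe the passages of $T_s$ and $\bar T_s$ through the boxes. The matrices $C_j$ have invertible limits as $s\to0$. They preserve orientation, because $d\psi\wedge d\ell=dz_2\wedge d\zeta_2$ on the normal planes. Lift the action of $W_0$ on the circle of directions to the real line, continuously in $s$. The $C_j$ contribute bounded displacements, whereas those of $\Phi_\pm$ tend to $-\infty$. The translation number of the lift is therefore continuous and unbounded, and for some $s$ it is an irrational multiple of $\pi$. A matrix with a real eigenvalue has translation number in $\pi{\bf Z}$. Since $\det W_0=1$, the lemma follows.
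\end{proof}

Fix this $s$, and a Euclidean norm $\|\cdot\|$ on the $\xi$-plane that is invariant under $W_0$. A \emph{word} is a finite concatenation of sequences \eqref{block}, with possibly different values of $\varphi$. Its matrix is the corresponding product of the $W_\varphi$.

\begin{proposition}\label{steer}
For every $\xi$ there is a word whose matrix $W$ satisfies $\det W>2$ and $\|W\xi\|<1/2$.
\end{proposition}

\begin{proof}
The multiples of the rotations of our norm form a 2-dimensional linear space. By Lemma \ref{repulsive} and analyticity, all but finitely many $W_\varphi$ lie outside this space and have determinant different from 1. Choose such a $\varphi$ with $D=\det W_\varphi>1$. Then $\det W_{-\varphi}=1/D$.

The least singular value of $W_\varphi$ is smaller than $D^{1/2}$, and that of $W_{-\varphi}$ is at most $D^{-1/2}$. So there are numbers $\tau_+$ and $\tau_-$, larger than these respective singular values, with $\tau_+\tau_-<1$. The positive powers of $W_0$ are dense among the rotations. Hence for every vector there is a $k$ such that $W_{\pm\varphi}W_0^k$ multiplies its norm by at most $\tau_\pm$.

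Apply this operation $n+j$ times with the plus sign and $n$ times with the minus sign. The resulting matrix has determinant $D^j$ and multiplies $\|\xi\|$ by at most $\tau_+^j(\tau_+\tau_-)^n$. Choose first $j$ and then $n$ large.
\end{proof}

\section{Singularities}

\subsection{Following one scattering orbit}

We return to the sphere. Given $\rho$ and $\omega>0$, a regular $C^1$ arc in a gate from which flights start is called \emph{admissible} if its tangent vectors satisfy
$$|d\theta|+|d\xi|\le\sqrt\rho\,|d\log a|$$
and $\log a$ varies along it by exactly $\omega$.

\begin{lemma}\label{step}
Let $\gamma$ be one of the orbits in \eqref{block}, and let $\beta>0$. For every large $\rho$ there are $\delta_0,\omega_0\in(0,1/2)$, and for every $\omega\le\omega_0$ there are $a_*,C>0$, with the following property.

Consider an admissible arc with $|\xi|\le\delta_0$ and $a\le a_*$, whose flights lead to the entrance gate of $\gamma$. It contains at least $1/(Ca)$ disjoint closed subarcs, each of which the flow carries onto an admissible arc in the exit gate of $\gamma$. The passage takes a physical time at most $C\sqrt a$, and the final coordinates $(a_2,\theta_2,\xi_2)$ satisfy
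\begin{gather}
|\xi_2-N(\gamma)\xi|\le\beta|\xi|,\qquad|\log(\Lambda/\Lambda_2)-\log G(\gamma)|\le\beta,\label{shadow}\\
\frac1{Ca}\le\Big|\frac{d\log a_2}{d\log a}\Big|\le\frac Ca.\label{expand}
\end{gather}
\end{lemma}

\begin{proof}
The gain is analytic and not constant on the family of $\gamma$. So near $\gamma$ there is a compact parameter interval $J$ on which $\log G$ has nonzero derivative, and on which $N$ and $\log G$ are within $\beta/2$ of their values at $\gamma$. By Lemma \ref{asym}, for large $\rho$ we can use the entrance phase $\theta_1$ as a parameter on $J$. Writing $\Theta$ for the exit phase, we have
\begin{equation}\label{twist}
|d\theta_1|+|d\Theta|\le K\log\rho\ |d\log G_\rho|
\end{equation}
on $J$, with $K$ independent of $\rho$.

Fix $\rho$, and rescale as in Section 3.3 with $\lambda=a_1$, the size at the entrance. The gates are transverse to the flow. Hence the passage from entrance to exit on the sphere is a map
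$$(a_1,\theta_1,\xi_1)\mapsto(a_2/a_1,\theta_2,\xi_2)$$
that is analytic near $\{0\}\times J\times\{0\}$, and it takes a time $O(a_1^{3/2})$. Its first two components are even in $\xi_1$, and the third is odd. With $S_1=|d\log a_1|+|d\theta_1|+|d\xi_1|$, we obtain
\begin{align*}
\Lambda_1/\Lambda_2&=G_\rho+o(1),&\xi_2&=N_\rho\xi_1+o(|\xi_1|),\\
d\theta_2&=d\Theta+o(S_1),&d\xi_2&=N_\rho\,d\xi_1+o(S_1),
\end{align*}
and
$$d\log a_2=d\log a_1-2\,d\log G_\rho+o(S_1).$$
Here $G_\rho,N_\rho,\Theta$ are functions of $\theta_1$, and the symbol $o$ refers to $a_1,\xi_1\to0$ with $\rho$ fixed. Together with \eqref{C0} and Lemma \ref{asym}, this proves \eqref{shadow} whenever $\theta_1\in J$, provided that $\rho$ is large and then $\delta_0,a_*$ are small.

Along an admissible arc, \eqref{C1} becomes
$$d\theta_1=-\frac\pi{ba}\big(1+O(\rho^{-1/2})\big)d\log a,\qquad|d\log a_1|+|d\xi_1|=O(\rho^{-3/2})|d\theta_1|.$$
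So $\theta_1$ is monotone, and it runs through $J$ on at least $1/(Ca)$ disjoint subarcs. On each of them, \eqref{twist} shows that $d\log a_2/d\log G_\rho$ lies between $-3$ and $-1$, and that
$$|d\theta_2|+|d\xi_2|\le2K\log\rho\ |d\log a_2|\le\sqrt\rho\,|d\log a_2|.$$
This gives the condition on tangent vectors, as well as \eqref{expand}. The variation of $\log a_2$ on each subarc is at least that of $\log G_\rho$ on $J$. We take $\omega_0$ smaller than the latter, and shorten each subarc so that $\log a_2$ varies by exactly $\omega$.
\end{proof}

\subsection{Pseudocollisions}

We can now prove the main result.

\begin{theorem}\label{main}
There is a proper real-analytic subset $\mathcal E$ of $(0,\infty)^3$ with the following property. For all masses $(m_1,m_2,m_3)\notin\mathcal E$ and every $h\in{\bf R}$, the 3-body problem in ${\bf S}^2$ has solutions with energy $h$ and zero angular momentum that end in a pseudocollision at a finite time $t^*$, with
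\begin{equation}\label{osc}
\liminf_{t\to t^*}\max_{i<j}d_{ij}(t)=0,\qquad\limsup_{t\to t^*}\max_{i<j}d_{ij}(t)=\pi.
\end{equation}
Their initial conditions form a set of Hausdorff dimension $8$, which is the dimension of the level set $H=h$, ${\bf c}={\bf 0}$.
\end{theorem}

\begin{proof}
\emph{Choice of constants.} By Proposition \ref{steer} and compactness, there are finitely many words and a $\beta>0$ such that, for each $\xi^*$ with $\|\xi^*\|\le1$, one of these words $\gamma_1,\dots,\gamma_n$ has two properties:

(i) every sequence $\xi^0,\dots,\xi^n$ with $|\xi^0-\xi^*|\le\beta$ and $|\xi^j-N(\gamma_j)\xi^{j-1}|\le\beta|\xi^{j-1}|$ satisfies $\|\xi^n\|\le1$;

(ii) $G(\gamma_1)\cdots G(\gamma_n)\ge2e^{n\beta}$.

\noindent All terms of the sequences in (i) are bounded by a constant $K$. Choose $\rho,\delta_0,\omega_0$ so that Lemma \ref{step} applies to the finitely many orbits in these words, and put $\delta=\delta_0/K$. Choose $\omega\le\omega_0$ with $\omega\sqrt\rho\le\beta\delta$. Then $\xi$ varies by at most $\beta\delta$ on an admissible arc. Finally, take $a_*$ and $C$ from Lemma \ref{step}.

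\smallskip
\emph{Construction.} Consider the gate at the antipodal end of the channel $\fa$ from which flights start. For each $\theta$ and each $\xi$ with $\|\xi\|<\delta$, the segment $e^{-\omega}\bar a\le a\le\bar a$, with $\theta$ and $\xi$ fixed, is admissible. Here $\bar a$ is a small constant.

Given an admissible arc in this gate with $\|\xi\|\le\delta$ and $a\le\bar a$, choose the word that corresponds to $\xi^*=\xi/\delta$ at one of its points. Apply Lemma \ref{step} successively to the orbits of this word, keeping all the subarcs it provides. By \eqref{shadow}, $|\xi|$ remains at most $\delta_0$, and $a$ grows by at most a fixed factor. So the lemma remains applicable if $\bar a$ is small. At the end of the word we have admissible arcs in the original gate. By (i) they satisfy $\|\xi\|\le\delta$, and by (ii) the value of $\Lambda$ has been at least halved along each orbit.

We can therefore repeat the procedure indefinitely. Each initial segment acquires nested generations of disjoint closed intervals, one generation for each encounter. Let $\mathcal K$ be the intersection of the generations. Along an orbit starting in $\mathcal K$, the size $a^{(k)}$ after $k$ encounters is $O(e^{-ck})$ for some $c>0$, because the words have bounded length. The total physical time is thus
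$$t^*\le C\sum_k\sqrt{a^{(k)}}<\infty.$$
At the gates near triple collision all distances are $O(\rho a^{(k)})$, and at the other gates $d_{13}=\pi-O(\rho a^{(k)})$. So the regularized orbits starting in $\mathcal K$ satisfy \eqref{osc}. They stay in the domains of our charts, so they have no triple collisions or antipodal pairs before $t^*$.

\smallskip
\emph{Dimension on a segment.} We measure length by $\log a$ and allow $C$ and $c$ to change. Define a probability measure $\mathfrak m$ on $\mathcal K$ by dividing the mass of each interval equally among its subintervals of the next generation. By Lemma \ref{step}, an interval $\Delta$ of generation $k\ge1$ has mass at most $C^ka^{(0)}\cdots a^{(k-1)}$. By \eqref{expand}, its length is within a factor $C^k$ of $a^{(0)}\cdots a^{(k-1)}$. Therefore
$$\mathfrak m(\Delta)\le C^k|\Delta|,\qquad|\Delta|\le Ce^{-ck^2}.$$
Take any interval of small length $l$. Cover its intersection with $\mathcal K$ by the maximal intervals of the construction that meet it and have length at most $l$. They are disjoint and have total length at most $3l$. Their generations are $O(\sqrt{\log(1/l)})$, because their predecessors are longer than $l$. So the given interval has mass at most
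$$3l\exp\big(C\sqrt{\log(1/l)}\big)=l^{1-o(1)}.$$
By the mass distribution principle, $\mathcal K$ has Hausdorff dimension 1.

\smallskip
\emph{Removing the binary collisions.} In the 5-dimensional regularized energy manifold, the binary collisions form a 3-dimensional submanifold, to which the flow is nowhere tangent. The orbits through it meet our 4-dimensional gate in countably many immersed 3-dimensional manifolds. Project these manifolds to the 3-dimensional space of the variables $(\theta,\xi)$. By Sard's theorem, almost every $(\theta,\xi)$ is a regular value of all the projections, so its preimages are countable.

Thus on almost every initial segment only countably many orbits ever have a binary collision. Deleting them from $\mathcal K$ leaves a set of dimension 1. The remaining orbits lift to solutions of the original equations on $[0,t^*)$, with energy $h$ and ${\bf c}={\bf 0}$. By \eqref{osc}, their configurations have no limit at $t^*$, so they end in pseudocollisions.

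\smallskip
\emph{Full dimension.} For a Lipschitz map $f$ from a subset $E$ of a Euclidean space to ${\bf R}^n$, the Hausdorff measures satisfy
$$\int^*\mathcal H^{d}(E\cap f^{-1}(y))\,dy\le C\,\mathcal H^{d+n}(E),$$
see \cite[Theorem 7.7]{Mat}. Applied to the projection onto $(\theta,\xi)$, with $d<1$, this shows that our initial conditions have dimension 4 in the gate. Translation in time adds one dimension, and the rotations of the sphere add three.
\end{proof}

\subsection{Two bodies}

The number of bodies in Theorem \ref{main} cannot be lowered.

\begin{proposition}\label{two}
The 2-body problem in ${\bf S}^2$ has no pseudocollisions.
\end{proposition}

\begin{proof}
Let $t^*<\infty$. The energy integral keeps $d_{12}$ away from $\pi$. If $d_{12}$ stayed away from 0 along a sequence $t_k\to t^*$, the corresponding states would lie in a compact subset of phase space, and the solution would extend beyond $t^*$. So $d_{12}\to0$, and $|\dot\q_i|=O(d_{12}^{-1/2})$. The vector
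$$m_1\dot\q_1+m_2\dot\q_2={\bf c}\times\q_1+m_2(\q_2\times\dot\q_2)\times(\q_2-\q_1)$$
is then bounded. Hence $m_1\q_1+m_2\q_2$ converges, and so do $\q_1$ and $\q_2$.
\end{proof}

\section{Appendix}

We complete here the proof of Lemma \ref{repulsive} by studying $A_\varphi$ for $m_1=m_2=1$ and $m_3=\eta^2$, as $\eta\to0^+$. We fix $\varphi\in(0,\pi/2)$. The positive constants $c,C$ may depend on $\varphi$, but not on $\eta$.

\subsection{The orbit and its gain}

We have $\mu=1/2$, $\nu=\eta^2(1+O(\eta^2))$, $y=R-r/2$, and $B=1/r-\dot r^2/4$. Initially $r=r_0=\cos^2\varphi$ and $\dot r=\dot r_0=-2\tan\varphi$. The equations give
$$\ddot r=-\frac2{r^2}+f,\qquad\dot B=-\frac{\dot rf}2,\qquad\text{where}\quad f=-\eta^2\Big(\frac1{y^2}-\frac1{(y+r)^2}\Big).$$
Notice that $|f|\le\dot P$ and $P^2\le2\nu B$. So $\int|f|\,dt=O(\eta)$ as long as $B\le2$. On a fixed interval $|t|\le t_0$, the pair $(r,\dot r)$ therefore stays within $O(\eta)$ of a collision-free Keplerian motion, and $B=1+O(\eta)$.

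Put $\tau=t/\eta$. On the same interval, $dR/d\tau$ is bounded and $dr/d\tau=O(\eta)$. Since $y(0)=\eta^2(1+o(1))$ and $y\ge\eta^2/B$, the distance $y$ is comparable to $\eta^2$ for $|\tau|\le\eta^2$. Integrating $\dot P$, we find that $|P|\ge c\eta$ for all $|\tau|\ge\eta^2$. For these $\tau$ we also have $r\le1/B\le2\nu/P^2$. It follows that
$$r\le C,\qquad r\dot r^2\le4,\qquad y\ge c|\tau|$$
for all times. The last bound comes from $dr/d\tau=O(\eta)$ when $|t|\le t_0$, and from $r\le C$ otherwise. The definition of $B$ in \eqref{rep} now shows that, for fixed $\tau\ne0$,
\begin{equation}\label{bounce}
P/\eta\to\sqrt2\,{\rm sign}\,\tau,\qquad R\to r_0/2+\sqrt2\,|\tau|.
\end{equation}

Fix $\delta\in(0,1)$. For $|\tau|\ge\delta$, the bound $|f|\le2\eta^2r/y^3$ gives $|f|+|\dot rf|\le C_\delta\eta^2|\tau|^{-3}$. For $|\tau|\le\delta$ we have $f=-\dot P+O(\eta^2)$ and $\dot r=\dot r_0+o(1)$. The limits of $B$ as $t\to\pm\infty$ are $1/a_\pm$, where $a_\pm$ are the limits of $a$. Hence $a_\pm\to1$ and
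$$\frac1{a_+}-\frac1{a_-}=\sqrt2\,\dot r_0\,\eta+o(\eta).$$
So $G(A_\varphi)=\sqrt{a_-/a_+}\ne1$ for small $\eta$.

\subsection{The matrix}

By \eqref{limit}, the normal equation is
$$\dot\psi=\Big(\frac2{r^2}+\frac1{\nu R^2}\Big)\ell,\qquad\dot\ell=k\psi,\qquad k=\frac{\eta^2Rr}2\Big(\frac1{y^3}-\frac1{(y+r)^3}\Big).$$
Introduce $e=\psi+\dot r\ell$ and $L=\ell/\eta$. To first order, $\psi=2z_2/z_1$ and $\dot r=\zeta_1/z_1$, so $e=\zeta_1\zeta_2/2+2Bz_1z_2$. Thus $e$ is regular at binary collisions, and in the limits $t\to\pm\infty$,
\begin{equation}\label{xie}
\xi=e/2+i\eta L/\sqrt{a_\pm}.
\end{equation}
In these variables,
$$\frac{dL}{d\tau}=k(e-\eta\dot rL),\qquad\frac{de}{d\tau}=\eta^2\Big(\frac1{\nu R^2}+f\Big)L+\eta\dot rk(e-\eta\dot rL).$$

For $|\tau|\ge\delta$, the bound $k\le2\eta^2Rr^2/y^4$ gives $k(1+\dot r^2)\le C_\delta\eta^2|\tau|^{-3}$. By \eqref{bounce} and dominated convergence, the transition matrices for $(e,L)$ over $(-\infty,-\delta]$ and over $[\delta,\infty)$ both tend to
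$$\begin{pmatrix}1&g_\delta\\0&1\end{pmatrix},\qquad g_\delta=\int_\delta^\infty\frac{d\tau}{(r_0/2+\sqrt2\,\tau)^2}.$$
As $\delta\to0$, $g_\delta$ tends to $g=\sqrt2/r_0$.

For $|\tau|\le\delta$ we use the variables $(\psi,L)$, which differ from $(e,L)$ by a matrix $O(\eta)$-close to the identity. Here $dL/d\tau=k\psi$ with $k>0$, and $d\psi/d\tau$ is $L$ times a coefficient in $(0,C]$. So the transition matrix $(t_{ij})$ has positive entries and determinant 1, and
$$t_{21}\ge\int_{|\tau|\le\eta^2}k\,d\tau\ge c\eta^{-2}.$$
Along the solution that starts at $(1,0)$, the component $L$ increases to $t_{21}$. Hence $t_{11}\le1+C\delta t_{21}$. The same argument in backward time gives $t_{22}\le1+C\delta t_{21}$. Since also $t_{12}<t_{11}t_{22}/t_{21}$, we obtain
$$\frac1{t_{21}}(t_{ij})=\begin{pmatrix}0&0\\1&0\end{pmatrix}+O(\delta)+o(1).$$

Let first $\eta\to0$ and then $\delta\to0$. After multiplication by a positive scalar, the transition matrix for $(e,L)$ over the whole orbit converges to
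$$\begin{pmatrix}1&g\\0&1\end{pmatrix}\begin{pmatrix}0&0\\1&0\end{pmatrix}\begin{pmatrix}1&g\\0&1\end{pmatrix}=\begin{pmatrix}g&g^2\\1&g\end{pmatrix},\qquad g=\frac{\sqrt2}{\cos^2\varphi}.$$
By \eqref{xie} and $a_\pm\to1$, the same holds for $D^{-1}N(A_\varphi)D$, where $D={\rm diag}(1/2,\eta)$ does not depend on $\varphi$. Three distinct values $\varphi_1,\varphi_2,\varphi_3\in(0,\pi/2)$ give distinct values of $g$, hence linearly independent limits. So the matrices $N(A_{\varphi_j})$ are linearly independent for small $\eta$, as required.

\begin{thebibliography}{99}

\bibitem{AB} A.~Arsie and N.~A.~Balabanova, Collision trajectories and regularisation of two-body problem on $S^2$, \emph{J. Geom. Phys.} {\bf 191} (2023), 104883.

\bibitem{Dia} F.~Diacu, On the singularities of the curved $n$-body problem, \emph{Trans. Amer. Math. Soc.} {\bf 363} (2011), 2249--2264; arXiv:0812.3333.

\bibitem{DPS} F.~Diacu, E.~P\'erez-Chavela, and M.~Santoprete, The $n$-body problem in spaces of constant curvature, arXiv:0807.1747.

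\bibitem{Ger} J.~L.~Gerver, The existence of pseudocollisions in the plane, \emph{J. Differential Equations} {\bf 89} (1991), 1--68.

\bibitem{GHX} J.~Gerver, G.~Huang, and J.~Xue, A new mechanism for noncollision singularities, preprint, 2022.

\bibitem{MM} J.~N.~Mather and R.~McGehee, Solutions of the collinear four body problem which become unbounded in finite time, \emph{Lecture Notes in Physics} {\bf 38}, Springer, 1975, 573--597.

\bibitem{Mat} P.~Mattila, \emph{Geometry of Sets and Measures in Euclidean Spaces}, Cambridge University Press, 1995.

\bibitem{McG} R.~McGehee, Triple collision in the collinear three-body problem, \emph{Invent. Math.} {\bf 27} (1974), 191--227.

\bibitem{Moe} R.~Moeckel, Chaotic dynamics near triple collision, \emph{Arch. Rational Mech. Anal.} {\bf 107} (1989), 37--69.

\bibitem{Pai} P.~Painlev\'e, \emph{Le\c cons sur la th\'eorie analytique des \'equations diff\'erentielles}, Hermann, Paris, 1897.

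\bibitem{Sim} C.~Sim\'o, Masses for which triple collision is regularizable, \emph{Celestial Mech.} {\bf 21} (1980), 25--36.

\bibitem{Xia} Z.~Xia, The existence of noncollision singularities in Newtonian systems, \emph{Ann. of Math.} {\bf 135} (1992), 411--468.

\bibitem{Xue} J.~Xue, Non-collision singularities in a planar 4-body problem, \emph{Acta Math.} {\bf 224} (2020), 253--388.

\bibitem{Zei} H.~von Zeipel, Sur les singularit\'es du probl\`eme des $n$ corps, \emph{Ark. Mat. Astr. Fys.} {\bf 4}, no.~32 (1908), 1--4.

\end{thebibliography}

\end{document}
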